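# Curves from curves: superrigidity for moduli spaces and mapping class groups in genus at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g\ge4$. We prove that every nonconstant holomorphic map $\mathcal M_{g,n}\to\mathcal M_{h,m}$ is a covering construction, with no restriction on $h$, $m$ or $n$. We also prove that every homomorphism from a mapping class group of genus $g$ to another mapping class group, with infinite irreducible image, is induced by a branched cover. Both results extend to finite-index subgroups, provided that some power of a nonseparating Dehn twist has image of infinite order. For $g\ge 4$ this answers a question of McMullen and Farb on maps $\mathcal M_g\to\mathcal M_h$, and a question of Antonakoudis, Aramayona and Souto.

## 1. Introduction

Chen and Salter [CS] explain the exceptional homomorphism $B_4\to\operatorname{Aut}^+(F_2)$ as the monodromy of a family of curves. One takes the double cover of the line branched at four points and marks the two points over $\infty$. Covering, marking and forgetting are the standard ways to make one family of curves out of another, and hence to make homomorphisms between mapping class groups. The basic problem in the subject is whether, outside low complexity, they are the only ways. We show that they are when the source has genus at least four.

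Throughout, $S$ is a closed connected oriented surface of genus $g\ge4$ with $n\ge0$ marked points. The surface $S'$ is closed, connected and oriented, of genus $h$ with $m$ marked points, where $3h-3+m>0$. We write $\mathcal T$, $\operatorname{Mod}$ and $\operatorname{PMod}$ for Teichmüller space, the mapping class group and the pure mapping class group.

**Definition.** A *marked cover* is an orientation-preserving branched cover $\pi:S'\to S$ such that every branch value of $\pi$, and the image of every marked point of $S'$, is a marked point of $S$. Pulling back complex structures gives a holomorphic map $\pi^*:\mathcal T(S)\to\mathcal T(S')$, called a *covering construction*. A homomorphism $\rho$ from a subgroup $\Gamma\le \operatorname{Mod}(S)$ to $\operatorname{Mod}(S')$ is *induced by $\pi$* if each $\gamma\in\Gamma$ has a representative that lifts through $\pi$ to a representative of $\rho(\gamma)$.

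Covers of degree one give the forgetful maps.

**Theorem A.** *Let $\Gamma\le\operatorname{Mod}(S)$ have finite index, let $\rho:\Gamma\to\operatorname{Mod}(S')$ be a homomorphism, and let $F:\mathcal T(S)\to\mathcal T(S')$ be a nonconstant $\rho$-equivariant holomorphic map. Assume one of the following.*

*(i) $F$ descends to a map of coarse moduli spaces $\mathcal T(S)/\operatorname{PMod}(S)\to\mathcal T(S')/\operatorname{Mod}(S')$. This holds if $\Gamma\supseteq\operatorname{PMod}(S)$.*

*(ii) Some power $T_a^N\in\Gamma$ of a nonseparating Dehn twist has image of infinite order.*

*Then $F=\pi^*$ for a marked cover $\pi$, and $\rho$ is induced by $\pi$.*

A subgroup of $\operatorname{Mod}(S')$ is *irreducible* if it preserves no nonempty multicurve.

**Theorem B.** *Let $\Gamma\le\operatorname{Mod}(S)$ have finite index, and let $\rho:\Gamma\to\operatorname{Mod}(S')$ have infinite irreducible image. Assume that $\Gamma\supseteq\operatorname{PMod}(S)$, or that (ii) holds. Then, after possibly reversing the orientation of $S'$, the homomorphism $\rho$ is induced by a marked cover.*

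**Corollary C.** *Suppose a finite-index subgroup of $\operatorname{Mod}(S)$ embeds in $\operatorname{Mod}(S')$. Then a smaller finite-index subgroup preserves a connected subsurface $W\subseteq S'$ on which its action is induced by a marked cover $W\to S$. Here $W$ is suitably oriented and its boundary curves are collapsed to marked points. In particular $h\ge g$.*

Theorem A says that every non-isotrivial family of smooth pointed curves over $\mathcal M_{g,n}$ covers the universal curve, with branching only over the marked points. For $n=0$, a nonconstant holomorphic map $\mathcal M_g\to\mathcal M_{h,m}$ comes from an unbranched cover. Thus $m=0$, the number $g-1$ divides $h-1$, and the lift to Teichmüller spaces is an isometric embedding.

### Previous results

Farb [Fa, Question 4.5] records McMullen's question whether all nonconstant holomorphic maps $\mathcal M_g\to\mathcal M_h$ come from covering constructions. The pointed version is posed in [DHMS, §1]. Antonakoudis, Aramayona and Souto [AAS, Question 1.3] ask whether every irreducible homomorphism between mapping class groups is realized by a holomorphic map. Theorems A and B answer these questions affirmatively for $g\ge4$, the second up to orientation. Theorem B is also a precise form, for irreducible homomorphisms, of the expectation usually attributed to Mirzakhani that homomorphisms between mapping class groups come from manipulations of surfaces; see [AS2].

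Earlier classifications for general $\mathcal M_{g,n}$ bound the genus of the target.

- For $g\ge6$ and $h\le2g-2$, homomorphisms were classified by Aramayona and Souto [AS1], and holomorphic maps in [AAS].
- The best previous range is $g\ge4$ and $h\le3\cdot2^{g-3}$. It is due to De Pool [DP] for homomorphisms, and to De Pool and Souto [DS] for holomorphic maps.

In these ranges the only nonconstant holomorphic maps are forgetful. For larger $h$, nontrivial covers do occur [ALS, DS].

Two related results have no bound on the size of the target. Benirschke and Serván [BS] proved that *isometric embeddings* of Teichmüller spaces are covering constructions. De Pool, Huxford, Minahan and Schillewaert [DHMS] classified the irreducible homomorphisms between braid groups $B_n\to B_m$ for $n\ge5$. We use none of these classifications.

### Scope

Some genus hypothesis is needed, as the hyperelliptic quotient $\mathcal M_2\to\mathcal M_{0,6}/\mathfrak S_6$ shows. We do not settle genus three. For general finite-index subgroups we do not remove hypothesis (ii). Removing it from Theorem B would show that no finite-index subgroup of $\operatorname{Mod}(S)$ surjects onto a nonabelian free group, which to our knowledge is open.

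### Outline

When a curve $a$ is pinched on $X$, a multicurve $\varphi(a)$ is pinched on $F(X)$. Using positivity of cotangent line classes, we show that $a\mapsto\varphi(a)$ defines a linear map on first cohomology (§§2–3). An obstruction of Keel shows that this map is nonzero (§4). The Schwarz lemma and projective duality turn it into a map of curves $F(X)\to X$ (§5). In §6 we show that (i) implies (ii). In §7 we deduce Theorem B, using the harmonic maps of Daskalopoulos and Mese.

## 2. Degenerations

Curves on a marked surface are simple, essential, nonperipheral, and taken up to isotopy. A curve is *balanced* if it separates the surface into two pieces of positive genus. Cohomology is always that of the closed surface.

We regard a component $U$ of the complement of a multicurve as a closed surface, with one extra marked point for each adjacent side of a curve. Its Deligne–Mumford space is $\overline M_U$. Divisor classes and line bundles have rational coefficients.

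### 2.1. Three standard facts

**(R) Rigidity** [IS, AAS]. Two nonconstant holomorphic maps from the universal cover of a smooth quasiprojective variety to a Teichmüller space coincide if they are equivariant for the same homomorphism.

**(P) Positivity.** Each cotangent line class $\psi_i$ on a moduli space of stable pointed curves is nef. It has positive degree on every complete curve that meets the interior.

We recall the reason. On the total space of a non-isotrivial, generically smooth stable family over a curve, the class $L=\omega(\sum s_j)$ satisfies $L^2>0$ by [Co], and $L\cdot s_i=0$. The Hodge index theorem gives $\deg\psi_i=-s_i^2>0$. Nefness follows by applying this to the component that carries the marked point.

**(T) Test curves** [GKM, Theorem 2.1]. Let $R$ be a marked surface of genus at least three, and consider a class
$$\ell\lambda+\sum_i\beta_i\psi_i-\sum_x w(x)\delta_x$$
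on $\overline M_R$. Here $x$ runs over the $\operatorname{PMod}(R)$-orbits of curves. Write $w_0$ for the value of $w$ on nonseparating curves, and let $x_1$ bound an unmarked one-holed torus. There are one-dimensional strata on which the class has the following degrees, up to positive factors:
$$\text{(T1)}\ \ \ell-12w_0+w(x_1),\qquad \text{(T2)}\ \ 2w_0-w(x),\qquad \text{(T3)}\ \ w_0,\qquad \text{(T4)}\ \ w(x).$$
In (T2) and (T4), $x$ is any balanced curve. The stratum in (T1) varies an unmarked one-holed torus. The stratum in (T3) varies an unmarked four-holed sphere with connected complement.

### 2.2. Extension to the boundary

Fix $F$ and $\rho$ as in Theorem A, and put $G=\operatorname{PMod}(S)$. Choose a finite-index normal subgroup $\Gamma_0$ of $G$, contained in $\Gamma$, such that $\Gamma_0$ and $\rho(\Gamma_0)$ act trivially on the mod $3$ homology of the punctured surfaces. Then $F$ defines a holomorphic family of pointed curves over the smooth quasiprojective variety $B=\mathcal T(S)/\Gamma_0$. This family is algebraic. Over curves that follows from Imayoshi's extension theorem [Im], and the general case reduces to curves by [JK].

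We make the situation $G$-equivariant by induction. Let $\gamma_1=1,\dots,\gamma_r$ represent $G/\Gamma_0$, and let $\Sigma$ be the disjoint union of $r$ copies of $S'$. The map
$$X\longmapsto \big(F(\gamma_i^{-1}X)\big)_i\in\mathcal T(\Sigma)=\mathcal T(S')^r$$
is equivariant for the induced homomorphism $\hat\rho:G\to\operatorname{Mod}(\Sigma)$. The group $G$ permutes the components of $\Sigma$ transitively.

For a multicurve $P\subset S$, let $\mathcal T_P=\prod_U\mathcal T(U)$ be the stratum of the augmented Teichmüller space where $P$ is pinched; see [HK]. The product is over the components $U$ of $S\setminus P$. Near a point of this stratum there are plumbing coordinates $t_a$, for $a\in P$.

Adjoin the roots $t_a^{1/N}$, with $N$ sufficiently divisible. Then our family extends to a family of stable pointed curves. It extends over the generic points of the boundary by stable reduction, and hence over the whole normal crossings boundary by [dJO, Mo]. Each node $a'$ of the central fibre has a local equation
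$$\xi\eta=(\text{unit})\cdot\prod_{a\in P}t_a^{c(a,a')},\qquad c(a,a')\in\mathbb Q_{\ge0}.\tag{1}$$
By the Picard–Lefschetz formula,
$$\hat\rho(T_a^N)=\prod_{a'}T_{a'}^{Nc(a,a')}.$$
So $c(a,a')$ depends only on the curves $a\subset S$ and $a'\subset\Sigma$, and it is $G$-invariant. Put
$$\varphi(a)=\{a':c(a,a')>0\},\qquad\varphi(P)=\bigcup_{a\in P}\varphi(a).$$
Hypothesis (ii) says that $\varphi(a)\neq\emptyset$ for one, and hence every, nonseparating curve $a$.

Our map therefore extends continuously to the augmented Teichmüller spaces, and sends $\mathcal T_P$ holomorphically to $\mathcal T_{\varphi(P)}$. For each component $W$ of $\Sigma\setminus\varphi(P)$ we get a holomorphic map
$$F_W:\mathcal T_P\to\mathcal T(W).$$
It is equivariant under a product of torsion-free finite-index normal subgroups $\Gamma_U\le\operatorname{PMod}(U)$. It descends to a morphism of normal projective varieties
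$$\overline B_P=\prod_U\overline B_U\longrightarrow\overline M_W,\qquad \overline B_U=\overline{\mathcal T}(U)/\Gamma_U.$$

Each side $s$ of a curve of $\varphi(P)$ is a marked point of some $W$. It therefore gives a nef class $\psi_s$ on $\overline B_P$. If $s$ and $\bar s$ are the two sides of $a'$, then in $\operatorname{Pic}(\overline B_P)\otimes\mathbb Q$ we have
$$\psi_s+\psi_{\bar s}=\sum_{a\in P}c(a,a')\,(\psi_{a_+}+\psi_{a_-})-E_{a'}.\tag{2}$$
Here $a_\pm$ are the sides of $a$. The divisor $E_{a'}$ has local equation $\prod_x t_x^{c(x,a')}$, where $x$ runs over the pinched curves not in $P$. Formula (2) follows from (1), because the conormal bundle of a boundary branch is the tensor product of the two cotangent lines at its node.

### 2.3. Moving components

Say that $W$ *moves with* $U$ if $F_W$ depends nontrivially on the factor $\mathcal T(U)$. A side of a curve of $\varphi(P)$ moves with $U$ if the component containing it does.

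**Lemma 2.1.**

*(a) A component $W$ moves with at most one component of $S\setminus P$.*

*(b) The set of components that move with $U$ is the same for every multicurve $P$ having $U$ as a complementary component.*

*(c) If $U'\subset U$, every component that moves with $U'$ lies in one that moves with $U$.*

*Proof.* Write $\mathcal T_P=\mathcal T(U)\times\mathcal T''$. If $F_W(\cdot,t)$ is nonconstant for one $t$, it is nonconstant for an open set of $t$. These maps are equivariant for the same homomorphism of $\Gamma_U$, so they coincide by (R). By analytic continuation, $F_W$ is independent of $t$. This proves (a).

Now enlarge $P$ to $P'$ and use continuity. If $F_W$ does not depend on $\mathcal T(U)$, then no piece of its limit on $\mathcal T_{P'}$ depends on a piece of $U$. Suppose instead that $W$ moves with $U$ and that the new curves lie outside $U$. By (a), the limit is the same map into $\mathcal T(W)$. So $W$ is also a component for $P'$, and it still moves with $U$. These two observations give (b) and (c). ∎

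## 3. A linear map on cohomology

**Lemma 3.1.** *Let $a$ be nonseparating, and let $x$ be a curve in $R=S\setminus a$ that is nonseparating or balanced in $R$. Then $\varphi(a)$ and $\varphi(x)$ have no curve in common.*

*Proof.* Put $w(x)=\sum_{a'\in\varphi(a)}c(x,a')\ge0$. By $G$-invariance, this depends only on the $\operatorname{PMod}(R)$-orbit of $x$. Take $P=\{a\}$ and sum (2) over $a'\in\varphi(a)$. It follows that
$$w(a)(\psi_{a_+}+\psi_{a_-})-\sum_xw(x)\delta_x$$
is nef on $\overline M_R$. The coefficient of $\lambda$ is zero, so (T1) and (T2) give
$$12w_0\le w(x_1)\le2w_0.$$
Hence $w_0=0$. Then (T2) gives $w(x)=0$ for every balanced $x$. ∎

**Lemma 3.2.** *Let $a$ be nonseparating and let $a'\in\varphi(a)$. There is a unique labelling $a'_+,a'_-$ of the sides of $a'$ with the following property. If $a\in P$, and the component $U$ of $S\setminus P$ containing the side $a_\pm$ has positive genus, then $a'_\pm$ moves with $U$.*

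*Proof.* A *handle at $a_\pm$* is an unmarked subsurface of genus one with two boundary curves, one of which is $a$, lying on the side $a_\pm$.

Let $U$ be a handle at $a_\pm$. Its other boundary curve, and every curve inside it, is nonseparating or balanced in $S\setminus a$. Take $P=\partial U$ and fix a smooth curve in the other factor of $\mathcal T_P$. By Lemma 3.1, formula (2) becomes
$$\psi_s+\psi_{\bar s}=c(a,a')\,\psi_{a_\pm}\qquad\text{on }\overline B_U.$$
The right side is nonzero, so at least one side of $a'$ moves with $U$.

Every handle at one side of $a$ has interior disjoint from some handle at the other side. By Lemma 2.1, no side of $a'$ moves with both. So exactly one side $s(U)$ moves with each handle $U$. Moreover $s(U_+)\ne s(U_-)$ for disjoint handles $U_+,U_-$ at opposite sides.

It remains to show that $s(U)$ is the same for all handles at $a_+$. Such a handle is a regular neighbourhood of the union of $a_+$ and a *tethered chain*. A tethered chain is a pair of curves meeting once, joined to $a_+$ by an arc. On a surface of genus at least three, any two tethered chains are connected by a sequence in which consecutive ones are disjoint [HV, Proposition 5.5]. This applies to $S\setminus a$, with its marked points treated as boundary circles.

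The complement of two disjoint tethered chains in $S\setminus a$ is connected and has genus $g-3\ge1$. So it contains a handle at $a_-$, and the two handles at $a_+$ select the same side. Call this side $a'_+$. Every handle at $a_-$ then selects the other side. The statement for general $U$ follows from Lemma 2.1(c). ∎

A co-orientation of a nonseparating curve $a$ thus co-orients every curve of $\varphi(a)$. Let
$$v(a)\in H^1(\Sigma;\mathbb Z)$$
be the class of this co-oriented multicurve, with every curve counted once. Reversing the co-orientation changes the sign of $v(a)$. The assignment $v$ is $G$-equivariant.

**Proposition 3.3.** *There is a $G$-equivariant linear map $H^1(S;\mathbb Z)\to H^1(\Sigma;\mathbb Z)$ that sends the class of each co-oriented nonseparating curve $a$ to $v(a)$.*

*Proof.* Let $k=2$ or $3$. Suppose that $a_1,\dots,a_k$ cut $S$ into two pieces $U$ and $V$ of positive genus, with each $a_i$ adjacent to both. Co-orient the $a_i$ into $U$.

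By Lemma 3.1, the sets $\varphi(a_i)$ are pairwise disjoint. By Lemma 3.2, each of their curves has one side that moves with $U$. Its other side moves with $V$, and hence not with $U$. So the union of the components that move with $U$ has boundary exactly $\bigsqcup_i\varphi(a_i)$, co-oriented inward. Therefore
$$v(a_1)+\dots+v(a_k)=0.\tag{3}$$

*The class $v(a)$ depends only on the class of $a$.* Suppose $a$ and $\tilde a$ bound an annulus containing marked points. Comparing both with a third curve, using (3) with $k=2$, gives $v(a)=v(\tilde a)$. So $v$ is invariant under isotopy in the closed surface. On a closed surface of genus at least three, homologous nonseparating curves are connected by a sequence of homologous curves in which consecutive ones are disjoint [Pu, Theorem 1.9]. Now apply (3) with $k=2$ again.

Thus $v$ is an odd function on the primitive vectors of $H^1(S;\mathbb Z)$. Suppose $e,f$ is a basis of an isotropic direct summand. Then $e,f,-e-f$ are represented by the boundary curves of a genus one subsurface, whose complement has genus $g-3\ge1$. So (3) gives
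$$v(e+f)=v(e)+v(f).\tag{4}$$

*Linearity.* Let $L$ be a direct summand, and suppose (4) holds for all pairs that extend to a basis of $L$. Then $v$ agrees with a linear map on the primitive vectors of $L$, since any two bases are related by elementary moves and sign changes. In particular, $v$ is linear on every isotropic summand.

Fix a symplectic basis $e_i,f_i$, and put
$$d_i=v(e_i+f_i)-v(e_i)-v(f_i).$$
For $i\ne j$, the vectors $e_i+f_j$ and $f_i+e_j$ span an isotropic summand. So do $e_i+f_i$ and $e_j+f_j$. The two pairs have the same sum, and expanding by (4) gives $d_i+d_j=0$. Since there are at least three indices, every $d_i$ vanishes.

This holds for every symplectic basis, so $v$ is linear on each plane $L_i=\langle e_i,f_i\rangle$. Finally, every primitive vector has the form $\sum m_ix_i$ with $x_i\in L_i$ primitive, and the $x_i$ span an isotropic summand. Hence $v$ is linear. ∎

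## 4. The linear map is nonzero

The next lemma is a three-point variant of Keel's example of a nef and big line bundle that is not semiample in characteristic zero [Ke].

Let $C$ be a smooth curve of genus at least two. Let $C[3]$ be the space of stable three-pointed curves whose unpointed stabilization is identified with $C$. It is the blow-up of $C^3$ along the small diagonal. Let $D\cong C\times C$ be the proper transform of $\{p_1=p_2\}$.

**Lemma 4.1.** *The bundle $\psi_1$ is trivial on $D$, but no positive power of it is trivial on an analytic neighbourhood of $D$.*

*Proof.* Let $z$ be a local coordinate on $C$, and put $z_i=z(p_i)$. Near $D$, the bundle $\psi_1$ is generated by $dz_1/(z_1-z_2)$. The residue trivializes it on $D$.

Suppose $\sigma$ trivializes $\psi_1^{\otimes k}$ near $D$. Its residue is a nonzero constant, which we normalize to $1$. Write
$$\sigma=\big(1+A_z(p_2,p_3)(z_1-z_2)+\cdots\big)\Big(\frac{dz_1}{z_1-z_2}\Big)^k .$$
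Near a point of $D$ where $p_3=p_2$, coordinates on $C[3]$ are $z_2$, $z_3-z_2$ and $(z_1-z_2)/(z_3-z_2)$. So for fixed $p_2$, the function $A_z(p_2,\cdot)$ is holomorphic on $C\setminus\{p_2\}$ and has at most a simple pole at $p_2$. Since $C$ is not rational, it is constant. Thus $A_z$ is a function of $p_2$ alone.

Under a change of coordinate $y=y(z)$, we have
$$A_z=A_y\,y'+\frac k2\,\frac{y''}{y'}.$$
So the functions $2A_z/k$ define a holomorphic connection on the tangent bundle of $C$. This is impossible, since that bundle has nonzero degree. ∎

**Lemma 4.2.** *Let $a$ and $x$ be disjoint curves whose union does not separate $S$. Label the sides of each by $\pm$ in any way. For every $a'\in\varphi(a)$ there are $x'\in\varphi(x)$ and an arc in $\Sigma$ from the side $a'_+$ to the side $x'_-$, with interior disjoint from $\varphi(a)\cup\varphi(x)$.*

*Proof.* Join $a_+$ to $x_-$ by an arc. This gives an unmarked pair of pants $\Pi$ with connected complement. It is bounded by $a_+$, by $x_-$, and by a side $b_+$ of a third curve $b$. In its complement choose a three-holed sphere $\Pi'$ that contains all the marked points and is bounded by $a_-$, $b_-$ and a curve $z$. Put
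$$U=S\setminus\Pi',\qquad V=U\setminus\Pi .$$
Both are unmarked and have genus $g-2\ge2$. The subsurface $V$ is bounded by $x_+$ and $z$. The boundary sides $a_+,b_+,z$ of $U$ give marked points $p_1,p_2,p_3$, so $\overline M_U=\overline M_{g-2,3}$. Pinching $x$ gives the divisor $\delta_{12}$, where $p_1$ and $p_2$ collide.

Take $P=\{a,b,z\}$ and fix a point of $\mathcal T(\Pi')$. The curves $b$ and $z$ are nonseparating in $S\setminus a$. A curve inside $U$ that separates $S\setminus a$ is balanced there. Indeed, one side contains the nonseparating curve $b$. The other side is unmarked and has at most two boundary circles, so it too has positive genus. By Lemma 3.1, formula (2) becomes
$$\psi_{a'_+}+\psi_{a'_-}=c\,\psi_1\quad\text{on }\overline B_U,\qquad c=c(a,a')>0.\tag{5}$$

*Step 1: neither side of $a'$ moves with $V$.* The class $\psi_1$ is trivial on $\delta_{12}$. Both terms on the left of (5) are nef, so both have degree zero on every curve lying over $\delta_{12}$. The claim follows from (P).

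*Step 2: the side $a'_-$ does not move with $U$.* Let $y$ be any curve that divides $U$ into two pieces of positive genus and separates $b$ from $z$. Let $U_1$ be the piece containing $a_+$. The complement of $U_1$ in $S$ is connected, has positive genus, and contains $a_-$. By Lemma 3.2, $a'_-$ moves with this complement. Hence it does not move with $U_1$.

Consider the map $\overline M_{g-2,3}\to\overline M_{g-2,2}$ that forgets $p_1$. Take its fibre over a one-nodal curve with two components of positive genus, one carrying $p_2$ and the other $p_3$. Along each component of this fibre, only a piece of type $U_1$ varies. So $\psi_{a'_-}$ has degree zero on the preimage of this fibre in $\overline B_U$.

All fibres are numerically proportional. So $\psi_{a'_-}$ has degree zero on the preimage of every fibre. Being nef, it has degree zero on each component of such a preimage.

Let $W^-$ be the component of $\Sigma\setminus\varphi(P)$ containing $a'_-$. By (P), the map $F_{W^-}$ is constant on the fibres of $\mathcal T(U)\to\mathcal T_{g-2,2}$. It therefore factors through $\mathcal T_{g-2,2}$. Forgetting $p_1$ identifies the stratum $\mathcal T(V)$, where $x$ is pinched, with $\mathcal T_{g-2,2}$. By continuity and Step 1, $F_{W^-}$ is constant on $\mathcal T(U)$.

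Formula (5) now reads $\psi_{a'_+}=c\,\psi_1$ in $\operatorname{Pic}(\overline B_U)\otimes\mathbb Q$.

*Step 3: the component $W$ of $\Sigma\setminus\varphi(P)$ containing $a'_+$ contains a curve of $\varphi(x)$.* Suppose not. Let $\widetilde D\subset\overline B_U$ be the image of the closed stratum where $x$ is pinched. By Step 1, the morphism $\overline B_U\to\overline M_W$ contracts $\widetilde D$ to a point. Since $c\,\psi_1=\psi_{a'_+}$ is pulled back from $\overline M_W$, a positive power of $\psi_1$ is trivial near $\widetilde D$.

Two distinct curves in $U$ that each cut off a pair of pants with $a_+$ and $b_+$ must intersect. So their closed strata are disjoint, and $\widetilde D$ is a connected component of the preimage of $\delta_{12}$. Hence $\widetilde D$ has arbitrarily small analytic neighbourhoods that are finite over neighbourhoods of $\delta_{12}$.

The norm of our trivialization then trivializes a positive power of $\psi_1$ near $\delta_{12}$. Pulling back to $C[3]$, for a curve $C$ of genus $g-2$, contradicts Lemma 4.1.

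*Conclusion.* Let $W_1$ be the component of $W\setminus\varphi(x)$ containing $a'_+$. By Step 3, it contains a side of some $x'\in\varphi(x)$. By Step 1, $W_1$ does not move with $V$. By Lemma 3.2, $x'_+$ does move with $V$. So $W_1$ contains $x'_-$, and we take an arc in $W_1$. ∎

**Proposition 4.3.** *If (ii) holds, there is a nonzero $\Gamma_0$-equivariant linear map $H^1(S;\mathbb Z)\to H^1(S';\mathbb Z)$.*

*Proof.* Choose $a$ and $x$ as in Lemma 4.2. By (ii), $\varphi(a)$ is nonempty. Cross one of its curves from the negative side to the positive side. Follow an arc from Lemma 4.2 to the negative side of a curve of $\varphi(x)$, and cross that curve. Apply the lemma with $a$ and $x$ exchanged to reach the negative side of a curve of $\varphi(a)$. Repeat.

Since $\varphi(a)$ is finite, part of this path closes up. The resulting loop crosses $\varphi(a)$ at least once, and always positively. So $v(a)\ne0$, and the map of Proposition 3.3 is nonzero. Since $G$ permutes the components of $\Sigma$ transitively, the projection of this map to the cohomology of each component is nonzero. ∎

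## 5. From cohomology to a cover

We now prove Theorem A under hypothesis (ii). For $X\in\mathcal T(S)$, write $Y=F(X)$. Let $Q(X)$ be the cotangent space at $X$. It consists of the quadratic differentials with at most simple poles at the marked points. Write $F^*:Q(Y)\to Q(X)$ for the coderivative.

Let $j:H^1(S;\mathbb R)\to H^1(S';\mathbb R)$ be the map from Proposition 4.3. The image of $\Gamma_0$ is Zariski dense in $\operatorname{Sp}_{2g}$. So every nonzero equivariant linear map out of $H^1(S;\mathbb C)$ is injective.

By the theorem of the fixed part [De, §4.1], the Hodge components of $j$ are flat over $B$. The components of types $(1,-1)$ and $(-1,1)$ are not injective, so they vanish. Thus $j:H^1(X)\to H^1(Y)$ is a morphism of Hodge structures for every $X$.

The pullback by $j$ of the intersection form of $S'$ is invariant, so it is a multiple of the intersection form of $S$. The multiple is positive by the Riemann relations. We rescale $j$ so that it preserves the forms.

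### 5.1. Two analytic lemmas

The first lemma uses the idea behind Kra's theorem on abelian Teichmüller discs [Kr].

**Lemma 5.1.** *Let $j:H^1(S;\mathbb R)\to H^1(S';\mathbb R)$ preserve the intersection forms and be a morphism of Hodge structures for every $X$. Let $\alpha,\beta$ and $\omega\ne0$ be holomorphic one-forms on $X$.*

*(a) $F^*(j\alpha\cdot j\beta)=\alpha\beta$.*

*(b) $\overline{j\omega}/j\omega$ is the unique Beltrami differential of norm at most one that represents $dF(\bar\omega/\omega)$.*

*Proof.* Extend $\alpha$ to a holomorphic family of one-forms. By Rauch's variational formula, $\int_X\alpha\beta\mu$ is a universal constant times the intersection pairing of $\nabla_\mu\alpha$ with $\beta$. Since $j$ is flat and preserves this pairing,
$$\int_Y j\alpha\cdot j\beta\cdot dF(\mu)=\int_X\alpha\beta\mu.$$
This is (a).

The Teichmüller metric is the Kobayashi metric [Ro], so $F$ does not increase it. Hence $dF(\bar\omega/\omega)$ has a representative $\nu$ with $|\nu|\le1$. For any such $\nu$, part (a) gives
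$$\int_Y(j\omega)^2\nu=\int_X|\omega|^2=\int_Y|j\omega|^2.$$
This forces $\nu=\overline{j\omega}/j\omega$ almost everywhere. ∎

Consequently, for every $q\in Q(Y)$,
$$\int_Yq\,\frac{\overline{j\omega}}{j\omega}=\int_X(F^*q)\,\frac{\bar\omega}{\omega}.\tag{6}$$

**Lemma 5.2.** *On a compact Riemann surface, let $\alpha,\omega$ be linearly independent holomorphic one-forms, and put $u=\omega/\alpha$. Let $q$ be a meromorphic quadratic differential with at most simple poles. Then the function*
$$I(t)=\int q\;\frac{\overline{\omega-t\alpha}}{\omega-t\alpha},\qquad t\in\mathbb C,$$
*determines, outside a finite set, the function*
$$\Phi(t)=\sum_{u(p)=t}\frac{q\,\bar\alpha/\alpha}{|du|^2}(p).$$

*Proof.* The function $\Phi$ is the density of the finite complex measure $u_*(q\,\bar\alpha/\alpha)$, and it is continuous outside a finite set. The function $I$ is the convolution of this measure with $\bar t/t$. As distributions, $\partial_{\bar t}^2(\bar t/t)=\partial_{\bar t}(1/t)$ is a nonzero multiple of the Dirac mass. So $\partial_{\bar t}^2I$ is a fixed nonzero multiple of $\Phi$. ∎

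### 5.2. Construction of the map of curves

Let $X$ be nonhyperelliptic, canonically embedded in $\mathbb P^{g-1}$. The forms $j\omega$ define a morphism $f:Y\to\mathbb P^{g-1}$ to the same projective space. Its image is an irreducible nondegenerate curve $X'$. We claim that $X'=X$.

Let $\omega$ have a multiple zero at $p\in X$. Choose $\alpha$ so that the hyperplane $\{\alpha=0\}$ avoids $p$ and the finite set $X'\cap\{\omega=0\}$. By (6) and Lemma 5.1(a), the triples
$$(\alpha,\ \omega,\ \alpha^2)\ \text{ on }X\qquad\text{and}\qquad(j\alpha,\ j\omega,\ (j\alpha)^2)\ \text{ on }Y$$
have the same function $I$. So they have the same function $\Phi$.

On $X$ we have $\Phi(t)=\sum|\alpha/du|^2$, which is unbounded near $t=0$ because $du(p)=0$. Therefore $0$ is a critical value of $j\omega/j\alpha$. By the choice of $\alpha$, the pullback under $f$ of the hyperplane $\{\omega=0\}$ is nonreduced. This hyperplane is thus tangent to $X'$, or it passes through one of the finitely many singular points of $X'$ or branch values of $f$.

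Hence the dual variety of $X$ lies in the union of the dual variety of $X'$ and finitely many hyperplanes. The dual variety of $X$ is an irreducible hypersurface and is not a hyperplane. So the two dual varieties coincide. Biduality gives $X'=X$.

We have constructed a nonconstant map $f_X:F(X)\to X$. On a suitable ball in $\mathcal T(S)$ these maps vary holomorphically and have a fixed degree $d$.

Consider the space of all pairs $(X,f)$, where $f:F(X)\to X$ is holomorphic of degree $d$. It is proper over $\mathcal T(S)$ by the Schwarz lemma. It is unramified because $H^0(Y,f^*T_X)=0$. So the irreducible component containing our local family is a finite covering space of $\mathcal T(S)$. Since $\mathcal T(S)$ is simply connected, $f_X$ extends to a holomorphic family over all of $\mathcal T(S)$.

This is the only holomorphic family of nonconstant maps $F(X)\to X$. Suppose $f_1$ and $f_2$ are two such families. Lemma 5.1(b) applies to both maps $f_i^*/\sqrt{\deg f_i}$. So for each $\omega$, the meromorphic function $f_1^*\omega/f_2^*\omega$ is real, hence constant. By linearity, the constant does not depend on $\omega$. The canonical embedding then gives $f_1=f_2$ for nonhyperelliptic $X$, and hence for all $X$.

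### 5.3. Branch points and marked points

Let $X$ be nonhyperelliptic, write $f=f_X$, and apply (6) with $j=f^*/\sqrt d$. For $q\in Q(Y)$, the differential
$$r=\operatorname{tr}_f q-F^*q$$
has at most simple poles, and $\int_Xr\,\bar\omega/\omega=0$ for every $\omega\ne0$. By Lemma 5.2, its function $\Phi$ vanishes for every choice of $\alpha$ and $\omega$.

Suppose $r$ has a pole at $p$. The system $|K_X-p|$ has no base points. So we can choose $\omega$ with simple zeros that vanishes at $p$ and at no other pole of $r$. Choose $\alpha$ with no zero in common with $\omega$. Near $t=0$, exactly one summand of $\Phi$ is unbounded. This is a contradiction, so $r$ is holomorphic.

Now let $p$ be an unmarked point of $X$. We have shown that $\operatorname{tr}_fq$ is holomorphic at $p$ for every $q\in Q(Y)$. Take a coordinate $z$ at $p$, and lift $\partial_z$ to a meromorphic vector field $\xi_0$ near $f^{-1}(p)$. Then
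$$\sum_{y\in f^{-1}(p)}\operatorname{Res}_y(q\,\xi_0)=\operatorname{Res}_p\big((\operatorname{tr}_fq)\,\partial_z\big)=0\qquad\text{for all }q\in Q(Y).$$
Let $\Delta$ be the divisor of marked points on $Y$. By Serre duality, there is a meromorphic section $\xi$ of $T_Y(-\Delta)$ that has the principal parts of $\xi_0$ along $f^{-1}(p)$ and no other poles.

The section $df(\xi)$ of $f^*T_X$ is holomorphic. That bundle has negative degree, so $df(\xi)=0$. But if $y\in f^{-1}(p)$ is ramified or marked, then $df(\xi-\xi_0)$ vanishes at $y$, and so $df(\xi)(y)=\partial_z\neq0$. Hence no point over $p$ is ramified or marked.

Thus all branch values of $f_X$, and the images of all marked points of $Y$, are marked points of $X$. By continuity this holds for every $X$.

Away from the marked sections, the family $f$ is therefore a covering map. A topological trivialization of the universal curve over $\mathcal T(S)$ lifts through it. This gives $F=\pi^*$, where $\pi$ is the marked cover underlying $f_X$ at a base point.

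Finally, let $\gamma\in\Gamma$. The elements $\gamma$ and $\rho(\gamma)$ act on the universal curves over $\mathcal T(S)$ and $\mathcal T(S')$. The composite $\gamma^{-1}\circ f\circ\rho(\gamma)$ is another holomorphic family of nonconstant maps $F(X)\to X$, so it equals $f$. In the trivializations just chosen, this says that a representative of $\rho(\gamma)$ lifts a representative of $\gamma$. This proves Theorem A under hypothesis (ii). ∎

## 6. Hypothesis (i) implies hypothesis (ii)

Assume (i), and suppose that $\varphi(a)=\emptyset$ for every nonseparating curve $a$. By §2.2, $F$ induces a nonconstant morphism
$$\mu:\overline M_{g,n}\to\overline M_{h,m}/\mathfrak S_m.$$
Let $L$ be the pullback of an ample class. It is nef and nonzero. By [AC] we can write
$$L=\ell\lambda+\sum_i\beta_i\psi_i-\sum_xw(x)\delta_x.$$
We show that all the coefficients vanish, which is a contradiction.

Let $U$ be an unmarked subsurface with connected complement. Assume that it is either a two-holed torus or a four-holed sphere. Its boundary curves are nonseparating. It also has a $G$-translate $U'$ with disjoint interior. For the four-holed sphere, build $S$ by joining two four-holed spheres along four tubes, and put the remaining genus and the marked points on one tube.

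Since $\varphi(\partial U\cup\partial U')$ is empty, $S'$ itself is a complementary component. By Lemma 2.1, it moves with at most one of $U$ and $U'$. By (i), it moves with one exactly when it moves with the other. So it moves with neither.

Hence $L$ has degree zero on the strata (T1) and (T3). From (T3) we get $w_0=0$. Then (T2) and (T4) give $w(x)=0$ for all balanced $x$, and (T1) gives $\ell=0$.

The remaining coefficients are indexed by the nonempty sets $J$ of marked points. Put $w_J=\beta_i$ if $J=\{i\}$. If $|J|\ge2$, put $w_J=w(x)$, where $x$ bounds a disc containing exactly the points of $J$.

Fix $J$ and a smooth curve $C$ of genus $g-2$. Define a map $C[3]\to\overline M_{g,n}$ as follows.

- At $p_1$, put the marked point $i$ if $J=\{i\}$. Otherwise attach a fixed rational curve carrying the points of $J$.
- At $p_2$ and $p_3$, attach fixed elliptic curves, the first carrying all the other marked points.

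Every node other than the one at $p_1$ is balanced. So $L$ pulls back to $w_J\psi_1$. This class is trivial on $D$, so $\mu$ contracts $D$ to a point. Hence a multiple of $w_J\psi_1$ is trivial near $D$. Lemma 4.1 gives $w_J=0$.

So $L=0$, a contradiction. This completes the proof of Theorem A. ∎

## 7. Homomorphisms

We use the following theorem. The target carries the Weil–Petersson metric.

**Theorem 7.1** (Daskalopoulos–Mese [DM, Theorem 1.2 and Corollary 1.3]). *Let $B$ be a complete Kähler manifold of finite volume with finitely generated fundamental group. Let $\rho:\pi_1(B)\to\operatorname{Mod}(S')$ have image containing two independent pseudo-Anosov elements. Suppose there is an equivariant map $\widetilde B\to\mathcal T(S')$ of finite energy. Then there is an equivariant pluriharmonic map $u:\widetilde B\to\mathcal T(S')$ of finite energy. If $du$ has real rank at least three at some point, then $u$ is holomorphic or antiholomorphic.*

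We also use standard properties of the Weil–Petersson metric; see [DS, §2]. It has negative sectional curvature, it is geodesically convex and CAT(0), and it is bounded above by a multiple of the Teichmüller metric.

Let $\rho$ be as in Theorem B.

### 7.1. Reductions

Bridson [Br] proved that in genus at least three, a Dehn twist has translation length zero in every isometric action of the mapping class group on a complete CAT(0) space. Apply this to the action induced from $\rho$ on a finite product of Weil–Petersson completions. A mapping class of translation length zero on such a completion is a root of a multitwist. So $\rho$ sends every power of a Dehn twist in $\Gamma$ to a root of a multitwist.

An infinite irreducible subgroup either contains two independent pseudo-Anosov elements or is virtually generated by one pseudo-Anosov element [Iv]. Suppose $\rho(\Gamma)$ is of the second kind. Then (ii) fails, by the previous paragraph. Also $\Gamma$ cannot contain $\operatorname{PMod}(S)$, because that group is perfect and an infinite virtually cyclic group is not. So $\rho(\Gamma)$ contains two independent pseudo-Anosov elements.

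Choose a finite-index normal subgroup $\Gamma_0\le\Gamma$ such that $\Gamma_0$ and $\rho(\Gamma_0)$ act trivially on the mod $3$ homology of the punctured surfaces. These groups are torsion-free, and in them every root of a multitwist is a multitwist [Iv]. In particular, $\rho$ sends multitwists in $\Gamma_0$ to multitwists.

Put $B=\mathcal T(S)/\Gamma_0$. Choose a smooth projective compactification $\widehat B$ with simple normal crossings boundary that maps to $\overline M_{g,n}$. Give $B$ a Kähler metric of Poincaré type. This metric is complete, has finite volume, and dominates a smooth metric on $\widehat B$.

### 7.2. A map of finite energy

Take a small polydisc in $\widehat B$, with boundary $z_1\cdots z_k=0$. Write $z_i=\exp\big(2\pi\sqrt{-1}\,(x_i+\sqrt{-1}\,y_i)\big)$. The local monodromies are commuting multitwists. So their images under $\rho$ have the form $\prod_{e\in P'}T_e^{m_{ie}}$, for a single multicurve $P'\subset S'$.

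Plumbing a fixed surface with nodes along $P'$ gives a holomorphic map $\mathbb H^{P'}\to\mathcal T(S')$. It carries the translation $\zeta_e\mapsto\zeta_e+1$ to the twist $T_e$. It is Lipschitz by the Schwarz lemma, and the image of $\{\operatorname{Im}\zeta_e\ge1\text{ for all }e\}$ is Weil–Petersson bounded. Compose it with
$$\zeta_e=\sum_im_{ie}x_i+\sqrt{-1}\,\Big(1+\sum_i|m_{ie}|\,y_i\Big).$$
This substitution is Lipschitz for the hyperbolic metrics. We obtain an equivariant Lipschitz map over the polydisc. It has bounded image on each component of the preimage of the polydisc in $\mathcal T(S)$.

Cover $\widehat B$ by finitely many such polydiscs, with local maps $u_1,\dots,u_N$. Choose smooth cutoffs $\chi_l:\widehat B\to[0,1]$ supported in them, such that the interiors of the sets $\{\chi_l=1\}$ cover $\widehat B$. By compactness and the boundedness just noted, the distances between the $u_l$ are bounded on the overlaps of the supports.

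Start with any equivariant map. For $l=1,\dots,N$, move it the fraction $\chi_l$ of the way to $u_l$ along geodesics. Near each point of $\widehat B$ some $\chi_l$ equals one, so the result there depends only on the local maps. Convexity of the distance shows that the result is Lipschitz. Since $B$ has finite volume, it has finite energy.

Theorem 7.1 now gives a $\Gamma_0$-equivariant pluriharmonic map $u:\mathcal T(S)\to\mathcal T(S')$ of finite energy.

### 7.3. The rank is at least three

If $du$ has rank at most one everywhere, the image of $u$ is a point or lies in a geodesic [Sa]. Then $\rho(\Gamma_0)$ is virtually cyclic, a contradiction.

Suppose the maximal rank is two. Following the method of Carlson and Toledo [CT], we construct a fibration of $B$ over a curve. We then apply Theorem A to it.

Pluriharmonicity means $\nabla_{\bar k}\partial_ju=0$. It implies $R(\partial_{\bar k}u,\partial_{\bar l}u)\,\partial_ju=0$. At a point of rank two, the image plane has negative curvature. So the vectors $\partial_ju$ cannot span its complexification. Hence $\ker du$ is a complex hyperplane there.

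Let $\bar u:B\to\mathcal T(S')/\rho(\Gamma_0)$ be the quotient map. By Sard's theorem, the image of the locus of rank at most one has zero two-dimensional Hausdorff measure. So almost every nonempty fibre of $\bar u$ is a closed complex hypersurface of $B$. By the coarea formula and finiteness of the energy, almost every such fibre has finite volume. These fibres are algebraic, by Bishop's extension theorem [Bi] and Chow's theorem.

We thus have uncountably many pairwise disjoint irreducible algebraic hypersurfaces of $B$ on which $\bar u$ is constant. The Hilbert scheme of $\widehat B$ has countably many components. So there is a positive-dimensional irreducible family of distinct irreducible hypersurfaces in which some of ours form a Zariski dense subset.

If two distinct members of this family met in $B$, then all nearby pairs would meet, and hence so would a general pair. This contradicts density. So the members are pairwise disjoint in $B$, and they are the general fibres of a rational map from $B$ to a curve. That map has no point of indeterminacy in $B$, since the fibres would meet there.

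We obtain a surjective morphism $p:B\to Z$ to a smooth curve, with connected general fibre $H$. Give $Z$ the orbifold structure defined by the multiple fibres. There is an exact sequence
$$\pi_1(H)\to\Gamma_0\to\Lambda=\pi_1^{\mathrm{orb}}(Z)\to1.$$
Since $\bar u$ is constant on infinitely many fibres, $\rho$ kills $\pi_1(H)$. So $\rho|_{\Gamma_0}$ factors through $\Lambda$. Thus $\Lambda$ is not virtually abelian, and $Z=\mathbb H/\Lambda$ for a lattice $\Lambda\le\operatorname{PSL}_2(\mathbb R)$. Let $\tilde p:\mathcal T(S)\to\mathbb H$ be a lift of $p$.

The map $\tilde p$ is equivariant under all of $\Gamma$. To see this, let $\gamma\in\Gamma$ act on $B$. The image of $\pi_1(\gamma H)$ in $\Gamma_0$ is finitely generated, normal, and killed by $\rho$. Its image in $\Lambda$ is a finitely generated normal subgroup of infinite index, so it is trivial. Hence $\tilde p$ descends to a holomorphic map from the quasiprojective variety $\gamma H$ to $\mathbb H$, which must be constant. So $\gamma$ permutes the fibres of $p$ and induces an automorphism of the orbifold $Z$. We get a homomorphism from $\Gamma$ onto a lattice $\Lambda'\supseteq\Lambda$ for which $\tilde p$ is equivariant.

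Choose a torsion-free normal subgroup $\Lambda''\le\Lambda'$ of finite index. Let $S''$ be the compactification of $\mathbb H/\Lambda''$, with its cusps and one further point marked. Moving that point gives a holomorphic embedding $\mathbb H\to\mathcal T(S'')$, equivariant for an injection $\Lambda'\to\operatorname{Mod}(S'')$.

The composite $\mathcal T(S)\to\mathbb H\to\mathcal T(S'')$ is nonconstant, holomorphic and $\Gamma$-equivariant. It satisfies (i) if $\Gamma\supseteq\operatorname{PMod}(S)$. It satisfies (ii) if $\rho$ does, because $\rho|_{\Gamma_0}$ factors through $\Lambda$. By Theorem A it is a covering construction. So one fixed compact Riemann surface maps onto every curve of genus $g$. This contradicts the theorem of de Franchis and Severi.

### 7.4. Proof of Theorem B

By §7.3 and Theorem 7.1, the map $u$ is holomorphic, after possibly reversing the orientation of $S'$. For $\gamma\in\Gamma$, the map $\rho(\gamma)^{-1}\circ u\circ\gamma$ is also nonconstant, holomorphic and $\rho|_{\Gamma_0}$-equivariant. By (R) it equals $u$. So $u$ is $\Gamma$-equivariant, and Theorem A applies. ∎

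### 7.5. Proof of Corollary C

Let $\rho:\Gamma\to\operatorname{Mod}(S')$ be the embedding. Pass to a finite-index subgroup whose image acts trivially on the mod $3$ homology of the punctured surface. Cut $S'$ along the canonical reduction system of the image. By [Iv], the group preserves each piece, and its image on each piece is either trivial, or infinite and irreducible.

The kernel of the action on all the pieces is an abelian normal subgroup of $\Gamma$. It contains no nontrivial power of a nonseparating Dehn twist, since such a power fails to commute with some of its conjugates. So (ii) holds for the action on some piece $W$, and Theorem B applies to $W$. By the Riemann–Hurwitz formula, $W$ has genus at least $g$. Hence $h\ge g$. ∎
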